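\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cut}{\mathrm{Cut}}
\newcommand{\Otil}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\arraystretch}{1.4}

\title{Deterministic Edge Connectivity\\ using a Linear Number of Cut Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a global min-cut of a simple $n$-vertex graph can be found deterministically with $O(n)$ cut queries. This matches the known $\Omega(n)$ lower bound. It improves the $\Otil(n^{5/3})$ bound of Anand, Saranurak and Wang, and the more recent $\Otil(n^{3/2})$ bounds. With the same number of queries, the algorithm learns a contraction of the graph on $O(n/\delta)$ vertices, where $\delta$ is the minimum degree, that preserves all non-trivial min-cuts.
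\end{abstract}

\tableofcontents

\section{Introduction}

The edge connectivity of an undirected graph $G=(V,E)$ is the least number of edges whose removal disconnects it. A cut of this size is a global min-cut. We study the problem in the \emph{cut-query} model. The algorithm knows $V$, and for any $S\subseteq V$ it may ask for $\Cut(S)$, the number of edges leaving $S$. Its cost is the number of queries, and computation between queries is free.

Randomized algorithms are well understood. Rubinstein, Schramm and Weinberg~\cite{RSW18} found a min-cut of a simple graph with $\Otil(n)$ queries.\footnote{The notation $\Otil(\cdot)$ suppresses factors polylogarithmic in $n=|V|$.} Mukhopadhyay and Nanongkai~\cite{MN20} extended this bound to weighted graphs, and Apers et al.~\cite{AEG22} reduced it to $O(n)$ for simple graphs. These algorithms may err.

Deterministic algorithms need $\Omega(n)$ queries, even to decide connectivity. Indeed, connectivity requires $\Omega(n\log n)$ bits of deterministic two-party communication~\cite{HMT88}, and a query can be simulated with $O(\log n)$ bits. The first deterministic algorithm to beat learning the whole graph~\cite{GK00} is due to Anand, Saranurak and Wang~\cite{ASW25} and makes $\Otil(n^{5/3})$ queries. Kenneth-Mordoch~\cite{Ken26} improved this to $\Otil(\min\{n\delta,n^2/\delta\})\le\Otil(n^{3/2})$, where $\delta$ is the minimum degree. The bound $\Otil(n^{3/2})$ was then obtained for weighted graphs by Lee~\cite{Lee26}, and through a faster max-flow algorithm by Buraczewski and Gawrychowski~\cite{BG26}. Both \cite{ASW25} and \cite{Ken26} leave the following question open.

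\begin{center}
\emph{Does deterministic edge connectivity require $\omega(n)$ cut queries?}
\end{center}

We show that it does not.

\begin{theorem}\label{thm:mincut}
A global min-cut of a simple $n$-vertex graph can be computed deterministically with $O(n)$ cut queries.
\end{theorem}

Hence the deterministic query complexity of the problem is $\Theta(n)$. Even for connectivity, the best earlier deterministic bound we know of is $O(n\log n/\log\log n)$~\cite{LC24}.

Theorem~\ref{thm:mincut} follows from a stronger statement. Call a cut \emph{trivial} if one side is a single vertex.

\begin{theorem}\label{thm:contract}
Let $G$ be a simple graph with minimum degree $\delta\ge1$. With $O(n)$ cut queries, one can deterministically find a partition of $V$ into $O(n/\delta)$ parts, together with the number of edges between every two parts, such that no non-trivial min-cut splits a part.
\end{theorem}

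The trivial cuts are read off from the degrees, so Theorem~\ref{thm:contract} determines \emph{all} min-cuts of $G$. Our results concern queries only. The constants are large, and we do not claim polynomial running time.

\paragraph{Related Techniques.}
Contractions that preserve the non-trivial min-cuts of a simple graph were introduced by Kawarabayashi and Thorup~\cite{KT19}. We use their rule that a vertex follows the majority of its neighbors. It is known that $O(n/\delta)$ parts suffice~\cite{LST21,GNT20}. The randomized constructions closest to ours are 2-out contraction~\cite{GNT20} and star contraction~\cite{AEG22}. Coin weighing was used to speed up spanning forest algorithms in~\cite{AEG22,LC24}, and our link systems adapt the forest certificates of Nagamochi and Ibaraki~\cite{NI92}. In place of random sampling we choose edges by a potential function, as \cite{JNS26} do for $s$-$t$ cuts. Our potential is built on the log-determinant regularizer that Christiano~\cite{Chr14} used in online learning.

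\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & Lower bound & Previous upper bound & This paper\\ \hline
Connectivity & $\Omega(n)$ \cite{HMT88} & $O\big(\frac{n\log n}{\log\log n}\big)$ \cite{LC24} & $O(n)$\\ \hline
Edge connectivity & $\Omega(n)$ \cite{HMT88} & $\Otil(n^{3/2})$ \cite{Ken26} & $O(n)$\\ \hline
\end{tabular}
\caption{Deterministic cut-query complexity on simple graphs.}
\end{table}

\section{Technical Overview}

With $O(n)$ queries we can afford to learn about $n$ edges, at $O(1)$ queries each. We must therefore find edges faster than by binary search, and choose them well.

\paragraph{Finding edges:}
By coin weighing, a vector with $n^{\Omega(1)}$ nonzero entries can be learned with $O(1)$ subset sums per nonzero entry. Suppose that many searches run in parallel, and that one query returns the sum of their answers. Then only the nonzero answers cost anything. Each search can split its range into $n^{\Omega(1)}$ pieces and pay only for the first nonempty piece, so it finishes at constant cost. The obstacle is that a query also counts edges running between different searches. In Section~\ref{sec:edges} we remove this interference in graphs with at most about $n^{1.1}$ edges.

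\paragraph{Global minimum cut:}
We maintain $O(n/\delta)$ \emph{cores}, which are vertex sets that no non-trivial min-cut splits. Each epoch moves a constant fraction of the $N$ remaining vertices into cores, at amortized cost $O(N)$. The main case is when these vertices have many neighbors among themselves. It takes three steps.

First, we learn $KN$ edges, for a large constant $K$, such that every partition into parts of size at most $\delta/100$ cuts half of them. For large $\delta$, greedily chosen stars suffice. For small $\delta$, edges must be found in large batches, and the oracle effectively decides which ones we get. However, each vertex has $\Omega(\delta)$ distinct neighbors, so it may refuse $\Omega(\delta)$ candidates. The log-determinant potential tells it which ones to refuse. Decomposing the learned graph gives $O(N/\delta)$ \emph{labels}, which predict the side of all but $2\delta/\kappa$ labeled vertices in any non-trivial min-cut. The constant $\kappa$ grows with $K$, while the bound on the number of labels does not.

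Second, we merge labels that are joined by many edge-disjoint paths of length two. Each vertex may be an end of only $\kappa$ paths, which limits the harm done by mispredicted vertices. Only $O(N)$ paths are needed, with a constant independent of $\kappa$, so few vertices reach this limit.

Third, once the merging stops, many vertices have almost all their neighbors attached to a single label. Such a vertex must lie on the side of that label, so it can be put into a core with no error at all.

\section{Preliminaries}

\paragraph{Graphs:}
Throughout, $G=(V,E)$ is simple. Each edge $uv$ gives two \emph{arcs}, $(u,v)$ and $(v,u)$. We write a cut as a nonconstant map $\chi:V\to\{0,1\}$. The algorithm begins by querying all degrees. An isolated vertex gives a min-cut, so we assume $\delta\ge1$. We also assume that $n$ exceeds a sufficiently large constant, since otherwise we can learn $G$.

\paragraph{Parameters:}
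Let $b=\lceil n^{1/1000}\rceil$, and note that $\log n=o(b)$. We speak of the \emph{high-degree case} if $\delta\ge b^5$, and of the \emph{low-degree case} if $\delta<b^5$. Logarithms are binary unless written $\ln$.

\paragraph{Types of queries:}
For $A,B\subseteq V$, not necessarily disjoint, let $e(A,B)$ be the number of arcs in $A\times B$. Checking the contribution of each edge gives
\[
e(A,B)=\sum_{v\in A\cap B}\deg(v)+\tfrac12\big[\Cut(A\setminus B)+\Cut(B\setminus A)-\Cut(A\cup B)-\Cut(A\cap B)\big].
\]
So such a \emph{count} costs $O(1)$ queries. A subgraph is \emph{accessible} if its counts cost $O(1)$ queries. The graphs $G$, $G[U]$ and $G\setminus E(G[U])$ are accessible, and they remain so after deleting any known edges. In an accessible subgraph, binary search finds an arc in $A\times B$, if there is one, with $O(\log n)$ queries.

\section{Edge-Finding Algorithm}\label{sec:edges}

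This section shows how to find edges at constant amortized cost. Section~\ref{sec:weigh} collects the weighing tools, and Section~\ref{sec:groups} applies them.

\subsection{Simple Primitives using Coin Weighing}\label{sec:weigh}

Results of this kind are standard~\cite{ER63,CK08,BM09}, and we prove the forms that we need. For a vector $x$ and a set $T$ of coordinates, write $x(T)=\sum_{i\in T}x_i$.

\begin{fact}[\cite{Erd45}]\label{fact:LO}
Let $x$ have $s\ge1$ nonzero entries, each of absolute value at least $a>0$. For a uniformly random set $T$,
$\Pr[|x(T)|<a/2]\le\binom{s}{\lfloor s/2\rfloor}2^{-s}\le(s+1)^{-1/2}$.
\end{fact}

\begin{lemma}\label{lem:tests}
Let $\mathcal X$ be a finite set of nonzero vectors, at most $M_s$ of which have support size $s$. Suppose that $m>2(s+\log M_s)/\log(s+1)$ for every support size $s$ that occurs. Then there are $m$ sets such that, for every $x\in\mathcal X$, one of them satisfies $|x(T)|\ge\frac12\min\{|x_i|:x_i\ne0\}$.
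\end{lemma}
\begin{proof}
By Fact~\ref{fact:LO}, $m$ independent random sets fail with probability at most $\sum_sM_s(s+1)^{-m/2}<\sum_{s\ge1}2^{-s}=1$.
\end{proof}

\begin{corollary}[Sparse recovery]\label{cor:sparse}
A vector $x\in\{0,\dots,n^2\}^{g}$ with $g\le n$ and unknown support size $h$ can be learned from $O(h+b)$ subset sums.
\end{corollary}
\begin{proof}
For $t\ge b$, apply Lemma~\ref{lem:tests} to the differences of distinct $t$-sparse vectors of this form. Here $s\le2t$ and $M_s=(2n^3)^s$. Hence $O(t\log n/\log t)=O(t)$ sums distinguish all $t$-sparse vectors.

Try $t=b,2b,4b,\dots$. If a $t$-sparse $x'$ agrees with the answers, ask for the sum of $x$ outside the support of $x'$. If this sum is zero, then $x$ is $t$-sparse and so $x=x'$. The test succeeds as soon as $t\ge h$.
\end{proof}

In particular, if a vertex has at least $h$ neighbors in a given set, we can learn $h$ of them with $O(h+b)$ queries. We find by binary search a prefix of the set with exactly $h$ neighbors, and recover them.

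\begin{corollary}[Noisy recovery]\label{cor:noisy}
Let $g\le b$, and let $a_1,\dots,a_g>b^4$ be known. Suppose that $z\in\{0,1\}^g$ and $|y_i-a_iz_i|\le2b^2$ for all $i$. Then $z$ can be learned from $O(b/\log b)$ subset sums of $y$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:tests} to the vectors $(a_i(z_i-z_i'))_i$ with $z\ne z'$, taking $M_s=(2eb/s)^s$. The quantity $s+\log M_s$ is $O(\sqrt b\log b)$ for $s\le\sqrt b$, and it is $O(b)$ for all $s\le b$. So $O(b/\log b)$ sets suffice. Any two candidates differ by at least $b^4/2>4b^3$ on one of these sets, while the noise in a sum is at most $2b^3$.
\end{proof}

\subsection{Finding One Edge per Group}\label{sec:groups}

Fix an accessible subgraph. All arcs and counts in this subsection refer to it.

Call rectangles $X_j\times Y_j$ \emph{independent} if $\sum_je(X_j',Y_j')$ costs $O(1)$ queries for all $X_j'\subseteq X_j$ and $Y_j'\subseteq Y_j$. For disjoint sets $X_j$, this holds in two situations:
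\begin{itemize}
\item all the $Y_j$ equal the same singleton;
\item the $Y_j$ are disjoint, and all arcs from $X_i$ to $Y_j$ with $i\neq j$ are known.
\end{itemize}

\begin{lemma}\label{lem:parallel}
Given $h\le n$ independent rectangles that each contain an arc, we can find an arc in each with $O(h+b^2)$ queries.
\end{lemma}
\begin{proof}
Split every $X_j$ into $b$ nearly equal pieces. For $i=1,\dots,b$, recover the vector of counts of the $i$-th pieces, over those $j$ for which no piece with an arc has been found yet. Each $j$ contributes one nonzero entry in total, so Corollary~\ref{cor:sparse} bounds the cost by $O(h+b^2)$. Replace $X_j$ by the piece found. After $1000$ repetitions every $X_j$ is a singleton. Then do the same for the $Y_j$.
\end{proof}

\begin{lemma}\label{lem:groups}
Let $A_1,\dots,A_g$ be disjoint nonempty vertex sets, called groups. Let $C\subseteq V$ satisfy $e(\bigcup_iA_i,C)\le n^{1.1}$. If $h$ groups have an arc into $C$, then we can find one such arc for each of them with $O(h+n^{0.9})$ queries.
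\end{lemma}
\begin{proof}
Recover the vector $(e(A_i,C))_i$ and discard the groups with no arc. Let $D=n^{0.3}$. At most $n^{0.8}$ groups have more than $D$ arcs into $C$, and we solve these by binary search. We divide the other groups into tasks, and then solve many tasks at once.

\paragraph{Forming tasks.}
Order $C$, and repeat the following while groups remain. By binary search, find the shortest prefix $P$ of what is left of $C$ that receives at least $b^2D$ arcs from the remaining groups. If there is none, let $P$ be all that is left. Let $c$ be the last vertex of $P$. Recover the remaining groups with an arc into $P$, and those with an arc to $c$. Solve the latter by Lemma~\ref{lem:parallel}. The others, fewer than $b^2D$ in number, form a \emph{task} with target set $P\setminus\{c\}$. Remove $P$ and all these groups.

A remaining group has no arc into a removed prefix, so every group is eventually removed. Each step but the last removes at least $b^2$ groups. Hence the total cost is $O(h+b^2)$. There are at most $h$ tasks, and their target sets are disjoint.

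\paragraph{Removing interference.}
Take a prime $k$ with $b^4D\le k=O(b^4D)$. Add fewer than $k^2$ empty tasks, and split the tasks into collections of size $k^2$. Consider a collection with $h'$ groups, and index its tasks by the points of $\mathbb F_k^2$. An arc \emph{interferes} on a line if it goes from a group of one task on the line to the target set of another task on the line.

One count per task and one per non-vertical line give the number of interfering arcs on each such line. Two points lie on only one line. So for one of the $k$ slopes, the lines of that slope have at most $Dh'/k\le h'/b^4$ interfering arcs in total. We learn these arcs, using one more count per task and one binary search per arc. The cost for the collection is $O(k^2+h')$.

\paragraph{Solving tasks.}
Process each line of the chosen slope in fewer than $b^2D$ rounds. A round takes one unsolved group from each unfinished task on the line and pairs it with the target set of that task. These rectangles are independent, so Lemma~\ref{lem:parallel} solves them. A line costs $O(1)$ per group plus $O(b^4D)=O(k)$.

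Summing over all collections gives $O(h+k^2)$ queries, and $k^2=O(n^{0.7})$.
\end{proof}

Next we allow each group to refuse some vertices.

\begin{corollary}\label{cor:blocked}
Let $A_1,\dots,A_g$ be disjoint groups, and let $B_1,\dots,B_g\subseteq V$ satisfy $\sum_ie(A_i,V\setminus B_i)\le n^{1.1}$. Suppose that $h$ groups $A_i$ have an arc into $V\setminus B_i$. We can find one such arc for each of them with $O(h+\rho n^{0.9})$ queries, where
\begin{itemize}
\item $\rho=O(\log n)$ if the $B_i$ are disjoint, and
\item $\rho=O(f\log n)$ if all $|B_i|\le f$, for some $f\ge1$.
\end{itemize}
\end{corollary}
\begin{proof}
We construct $\rho$ sets such that, whenever $u\notin B_i$, one of them contains $u$ and avoids $B_i$. In the first case, for each bit position and bit value, take the complement of the union of the $B_i$ whose index has that value in that position. In the second case, a random set of density $1/(f+1)$ serves a given pair $(i,u)$ with probability at least $1/(e(f+1))$. So a suitable family exists by a union bound.

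For each set $C$ of the family in turn, apply Lemma~\ref{lem:groups} to the unsolved groups with $B_i\cap C=\emptyset$.
\end{proof}

\begin{corollary}\label{cor:forest}
Suppose that $V$ is partitioned into groups, with at most $n^{1.1}$ arcs between different groups. We can find a set $F$ of edges that forms a maximal spanning forest after the groups are contracted, using $O(|F|+n^{0.9}\log^2n)$ queries.
\end{corollary}
\begin{proof}
Run Bor\r{u}vka's algorithm. In each of its $O(\log n)$ phases, apply Corollary~\ref{cor:blocked} with $A_i=B_i$ ranging over the current components. A phase that finds $h$ arcs adds at least $h/2$ edges to $F$.
\end{proof}

\section{Global Min-cut Algorithm}

We use only two properties of non-trivial min-cuts.

\begin{definition}
A cut is \emph{stable} if it has at most $\delta$ edges and every vertex has at least $\delta/2$ neighbors on its own side. A vertex set is \emph{solid} if no stable cut splits it.
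\end{definition}

\begin{theorem}\label{thm:solid}
With $O(n)$ cut queries, we can deterministically partition $V$ into $O(n/\delta)$ solid sets and learn the number of edges between every two of them.
\end{theorem}

Every non-trivial min-cut is stable, because moving a vertex with most of its neighbors on the other side would give a smaller cut. So Theorem~\ref{thm:solid} implies Theorem~\ref{thm:contract}. Theorem~\ref{thm:mincut} follows by returning the smallest among the trivial cuts and the cuts that split no part.

Section~\ref{sec:links} introduces the certificate used for merging, and Section~\ref{sec:cores} maintains the cores. Section~\ref{sec:cluster} finds clusters among the other vertices. Section~\ref{sec:together} completes the proof.

\subsection{Labelings and Link Systems}\label{sec:links}

\begin{definition}[Labeling]
A \emph{labeling} is a map $\ell:R\to\Lambda$ with $R\subseteq V$. It has \emph{error} at most $\theta$ if for every stable cut $\chi$ there is a map $\sigma:\Lambda\to\{0,1\}$ with $\chi(v)=\sigma(\ell(v))$ for all but at most $\theta$ vertices $v\in R$. We fix one such $\sigma$ for each $\chi$, and call the exceptional vertices \emph{wrong}.
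\end{definition}

\begin{definition}[Link system]
A \emph{link} is a path of $G$ with one or two edges and both ends in $R$. We view it as an edge between the labels of its ends. A \emph{link system} of capacity $\kappa$ consists of $3\delta+1$ forests on $\Lambda$, made of links, such that no edge of $G$ is used in two different forests and no vertex is an end of more than $\kappa$ links. Two labels are in the same \emph{class} if they are connected in every forest.
\end{definition}

We identify a class with the set of vertices that carry its labels. Edges used by links are \emph{spent}, and the others are \emph{fresh}. Spent edges are known, so the fresh edges form an accessible subgraph. The \emph{load} of a vertex of $R$ is the number of links ending at it, and the vertex is \emph{live} if its load is less than $\kappa$. A link of fresh edges between live vertices of different classes can always be \emph{added}, by putting it into a forest in which its two labels are disconnected. As links are added, classes only merge.

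\begin{lemma}\label{lem:links}
A link system has at most $4\delta|\Lambda|$ links. Suppose that the labeling has error $0$, or error at most $2\delta/\kappa$. Then for every stable cut, $\sigma$ is constant on each class.
\end{lemma}
\begin{proof}
There are $3\delta+1\le4\delta$ forests, which gives the first claim. Fix a stable cut. At most $\delta$ forests use a cut edge, and at most $2\delta$ forests contain a link with a wrong end. In any other forest, every link joins two labels with the same value of $\sigma$. Such a forest exists, and it connects the labels of each class.
\end{proof}

The next lemma adds links until each vertex sees essentially one class.

\begin{lemma}[Sweep]\label{lem:sweep}
Given a link system with $\Lambda\ne\emptyset$ and a set $W\subseteq V$, we can add links and choose a label $p(w)$ for each $w\in W$ so that, in the end, at most $b^4$ fresh edges join $w$ to live vertices outside the class of $p(w)$. If $t$ links are added and the number of classes drops by $j$, the cost is $O(|W|+b+t+b^2j)$.
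\end{lemma}
\begin{proof}
Once the required property holds for $w$, adding links preserves it. We process $W$ in batches of $b$ vertices, the last of which may be smaller. Call a fresh edge from $w$ to a live vertex \emph{usable} for $w$.

\paragraph{An attempt.}
For each $w$ in the batch, count its usable edges, say $a_w$. If $a_w\le b^4$, any label serves as $p(w)$. For the other vertices, assume for now that each has a class that receives all but at most $2b^2$ of its usable edges.

Number the classes in binary and fix a bit position. Let $y_w$ count the usable edges from $w$ to classes whose bit is $1$, and let $z_w$ be the bit of the dominant class of $w$. Then $|y_w-a_wz_w|\le2b^2$, and subset sums of $y$ are counts. So Corollary~\ref{cor:noisy} recovers $z$. Over all bit positions this costs $O(b\log n/\log b)=O(b)$.

Check the required property for each decoded class with one count. If decoding and all checks succeed, the batch is finished.

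\paragraph{After a failed attempt.}
The assumption was false. So some $w$ with $a_w>b^4$ has more than $2b^2$ usable edges outside any one class. Let $X$ be its median class, that is, the first class such that the classes up to and including $X$ receive at least $a_w/2$ usable edges. The classes before $X$ receive at most $a_w/2$ of them, and so do the classes after $X$. One of these two families receives more than $b^2$. This family and its complement therefore each receive at least $b^2$ usable edges of $w$.

We find such a vertex and bipartition with $O(b\log n)$ queries, by locating the median class of every vertex in the batch. Learn $b^2$ usable edges of $w$ on each side, and pair them into $b^2$ links through $w$. All their ends are distinct because $G$ is simple. Add these links one at a time, stopping early if any classes merge. Then make a new attempt.

A failed attempt costs $O(b^2)$ in all, and it either adds $b^2$ links or reduces the number of classes. Each batch has one successful attempt, which costs $O(b)$.
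\end{proof}

\subsection{Maintaining the Cores}\label{sec:cores}

The algorithm maintains disjoint nonempty solid sets called \emph{cores}. Cores may grow, and new ones may be created. The other vertices are \emph{free}. We write $U$ for the set of free vertices and $N=|U|$.

In the high-degree case we start with one core, consisting of an arbitrary vertex. In the low-degree case we start with the cores of the following lemma. From then on, fewer than $n^{1.1}$ arcs are not inside a core. Every use of Section~\ref{sec:groups} below concerns only such arcs.

\begin{lemma}\label{lem:initial}
In the low-degree case, $O(n)$ queries suffice to find between $1$ and $2n/\delta$ cores such that only $O(nb^6)$ edges are not inside a core.
\end{lemma}
\begin{proof}
We describe one round on a set $W$, starting with $W=V$.

\paragraph{Algorithm.}
Go through the vertices $w\in W$. If $w$ has at least $b^6$ unlabeled neighbors in $W$, learn them all and give them the label $w$. There are at most $|W|/b^6$ labels. Taking $\sigma(w)=\chi(w)$ shows that the error is at most $2\delta$, since every wrong vertex is an endpoint of a cut edge. If there are no labels, stop. Otherwise apply Lemma~\ref{lem:sweep} to $W$, starting from an empty link system of capacity $1$. For each class $X$, compute
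\begin{align*}
S_X&=\{w\in W: p(w)\text{ is a label of }X\text{ and }e(\{w\},X)>3\delta\},\\
S_X'&=\{u\in X: e(\{u\},S_X)>\delta\}.
\end{align*}
Record the set $S_X\cup S_X'$. The next round runs on the set $W'$ of labeled vertices that are no longer live.

\paragraph{Correctness.}
Fix a stable cut. By Lemma~\ref{lem:links}, the side $\sigma(X)$ is well defined. A vertex of $S_X$ has more than $\delta$ neighbors on this side, so it lies there. The same then holds for $S_X'$. Thus $S_X\cup S_X'$ is solid.

Each $w\in W$ ends with fewer than $b^6$ unlabeled neighbors in $W$. So at most $b^6|W|$ edges of $G[W]$ have an unlabeled endpoint. Now consider an edge $uw$ of $G[W]$, where $u$ is live and in class $X$. It lies inside $S_X\cup S_X'$ unless one of the following holds:
\begin{itemize}
\item it is spent (at most $8\delta|W|/b^6$ edges);
\item it is fresh and $p(w)$ is not a label of $X$ (at most $b^4$ edges per $w$);
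\item $p(w)$ is a label of $X$ but $w\notin S_X$ (at most $3\delta$ edges per $w$);
\item $w\in S_X$ but $u\notin S_X'$ (at most $\delta$ edges per $u$).
\end{itemize}
So all but $O(b^6|W|)$ edges of $G[W]$ lie inside a recorded set or inside $W'$.

\paragraph{Complexity.}
A round costs $O(|W|+b)$, and $|W'|\le8\delta|W|/b^6\le|W|/2$. Over all rounds we therefore make $O(n)$ queries, record at most $2n/b^6$ sets, and leave $O(nb^6)$ edges uncovered. The union of two intersecting solid sets is solid, so we merge overlapping sets to obtain the cores. If no nonempty set was recorded, we use a singleton.
\end{proof}

Labeling each core vertex by its core gives a labeling of error $0$. We keep one link system of unbounded capacity for this labeling throughout the algorithm, and call it the \emph{core system}. It stays valid when cores grow or are created. By Lemma~\ref{lem:links}, its classes are solid.

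\begin{lemma}\label{lem:consolidate}
We can add links to the core system and choose a core $p(u)$ for each free vertex $u$ so that at most $\delta/100$ fresh edges join $u$ to cores outside the class of $p(u)$. In the low-degree case, moreover, no fresh edge joins two different classes. If $t$ links are added and the number of classes drops by $j$, the cost is $O(N+t+\delta j+n^{0.95})$.
\end{lemma}
\begin{proof}
In the high-degree case, apply Lemma~\ref{lem:sweep} with $W=U$.

In the low-degree case, let $G'$ be the accessible graph of fresh edges with at least one endpoint in a core. By Lemma~\ref{lem:groups}, every free vertex that has an edge in $G'$ finds one, which we call its \emph{pointer}. Now process the forests $F_1,\dots,F_{3\delta+1}$ of the core system in turn.

For each component of $F_i$, form a group from its cores and the free vertices that point into them. Free vertices without a pointer are isolated in $G'$ and form singleton groups. Apply Corollary~\ref{cor:forest} to $G'$ to obtain a set $F$ of edges. Each edge of $F$ gives a link: either it joins two cores, or we extend it by the pointer of its free endpoint. Add all these links to $F_i$, which remains a forest. They may share pointers, but this is allowed within one forest. Replace the spent pointers, where possible, by Lemma~\ref{lem:groups}. The step costs $O(|F|+n^{0.9}\log^2n)$, and there are $O(b^5)$ steps.

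After the step for $F_i$, any two cores that meet a common component of $G'$ are connected in $F_i$. This stays true in later steps, because $G'$ only loses edges. In the end, each component of $G'$ meets at most one class. Let $p(u)$ be the core that $u$ points into, or any core if $u$ has no pointer.
\end{proof}

\subsection{Clustering the Free Vertices}\label{sec:cluster}

In this subsection and in Appendix~\ref{app:label} we assume that
\begin{equation}\label{eq:assume}
N\ge10^{12}\,n/\delta,\quad\text{and at least $N/2$ free vertices have at least $\delta/5$ neighbors in $U$.}
\end{equation}
In particular $\delta\ge10^{12}$. Let $T$ be the set of free vertices with at least $\delta/5$ neighbors in $U$. In the low-degree case, we remove from $T$ the vertices with more than $b^{12}$ neighbors in $U$. There are $O(N/b)$ of them, since $G[U]$ has $O(nb^6)=O(Nb^{11})$ edges. In both cases $|T|\ge N/3$. Our goal is the following lemma.

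\begin{lemma}\label{lem:cluster}
With $O(N+n^{0.95})$ queries we can find sets $Y_1,\dots,Y_q\subseteq U$ with $q\le100N/\delta$, a set $Z\subseteq T$ with $|Z|\ge N/200$, and an index $i(u)$ for each $u\in Z$, such that:
\begin{enumerate}
\item for every stable cut and every $i$, all but at most $\delta/100$ vertices of $Y_i$ lie on one side, which we denote by $\sigma(i)$;
\item each $u\in Z$ has at most $\delta/100$ neighbors in $U\setminus Y_{i(u)}$.
\end{enumerate}
\end{lemma}

Fix $\kappa=10^6$ and $\eps=10^{-5}$. We start from a labeling, whose construction is deferred to Appendix~\ref{app:label}.

\begin{lemma}\label{lem:label}
With $O(N+n^{0.95})$ queries we can find a set $R\subseteq T$ with $|R|\ge N/20$, and a labeling of $R$ with at most $100N/\delta$ labels and error at most $2\delta/\kappa$.
\end{lemma}

We build a new link system of capacity $\kappa$ for this labeling, using edges of $G[U]$. It is unrelated to the core system, and all edges start out fresh for it.

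\begin{lemma}\label{lem:close}
With $O(N+n^{0.95})$ queries we can build such a link system, a set $R^*\subseteq R$ with $|R^*|\ge N/100$, and a label $p(w)$ for each $w\in U$, with the following property. For all but at most $\eps\delta N$ arcs $(u,w)\in R^*\times U$, the vertex $u$ is in the class of $p(w)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:links} there are never more than $400N$ links. In the low-degree case, each $w\in U$ may also hold one \emph{pending} edge $uw$ with $u\in R$, which is half of a future link through $w$. A pending edge already counts as spent, and it counts towards the load of $u$. Hence at most $801N$ edges are spent, and the total load is at most $801N$. In particular, at most $N/1000$ vertices of $R$ cease to be live, and the spent edges account for at most $\eps\delta N/2$ arcs.

\paragraph{High-degree case.}
Apply Lemma~\ref{lem:sweep} with $W=U$, at cost $O(N+b)$. Let $R^*$ be the set of live vertices. At most $b^4N\le\eps\delta N/2$ fresh arcs violate the property.

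\paragraph{Low-degree case: small classes.}
Let $L=b^{18}$. A class is \emph{small} if it has fewer than $L$ vertices, and \emph{large} otherwise. For a class $X$, let $B_X$ be the set of vertices $w$ that hold a pending edge $uw$ with $u\in X$. These sets are disjoint.

We work in rounds. By Corollary~\ref{cor:blocked}, each small class $X$ finds a fresh arc $(u,w)$ with $u\in X$ live and $w\in U\setminus B_X$, if one exists. If fewer than $N/(100L)$ arcs are found, we stop. Otherwise we go through the arcs found. We skip an arc if its class has merged during this round, or if its edge has been spent during this round. Every other arc $(u,w)$ is \emph{used}, as follows.
\begin{itemize}
\item If $w$ holds no pending edge, then $uw$ becomes its pending edge.
\item If $w$ holds $u'w$, then the path $u,w,u'$ becomes a link, and $w$ no longer holds a pending edge.
\end{itemize}
In the second case $u'$ is not in the class $X$ of $u$. Indeed, $w\notin B_X$ at the start of the round, $X$ has not merged since, and $X$ has only one arc in this round. So the link fits into some forest. In both cases only the load of $u$ rises, and $u$ is still live, so the capacity is respected.

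At most $801N$ arcs are ever used, since each spends an edge. A used arc causes at most one skip through its edge. Merges cause at most $2|\Lambda|$ skips in total. So $O(N)$ arcs are found overall, and there are $O(L)$ rounds. The cost is $O(N+Ln^{0.9}\log n)=O(N+n^{0.95})$.

Call a small class \emph{closed} if it found no arc in the last round. The other small classes contain fewer than $N/100$ vertices. Since $|R|\ge N/20$, either the closed classes or the large classes contain at least $N/50$ vertices.

Suppose that the closed classes do, and let $R^*$ consist of their live vertices. Put $p(w)=\ell(u)$ if $w$ holds a pending edge $uw$, and choose $p(w)$ arbitrarily otherwise. Every fresh arc from a live vertex of a closed class $X$ to $U$ ends in $B_X$. So no fresh arc violates the property, and we are done.

\paragraph{Low-degree case: large classes.}
Otherwise, let $R'$ be the union of the classes that are now large. Let $R^*$ denote the set of currently live vertices of $R'$, so that $|R^*|\ge N/50-N/1000$ at all times. From now on we add only links with both ends in $R'$. In each forest at most $N/L$ components meet $R'$, so we add at most $4\delta N/L$ more links. This is few enough to afford binary search.

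By Lemma~\ref{lem:groups}, each $w\in U$ stores a fresh edge to $R^*$, if it has one. Process the vertices $w$ one at a time, repeating the following steps.
\begin{enumerate}
\item If the stored edge is no longer a fresh edge to $R^*$, replace it by binary search. If $w$ has no fresh edge to $R^*$, finish $w$ with an arbitrary $p(w)$.
\item Let $wu$ be the stored edge. Count the fresh edges from $w$ to vertices of $R^*$ outside the class of $u$. If there are none, finish $w$ with $p(w)=\ell(u)$.
\item Otherwise find such an edge $wu'$ by binary search, and add the link $u,w,u'$.
\end{enumerate}
Once $w$ is finished, all its fresh edges to $R^*$ end in the class of $p(w)$, and this stays true. So again no fresh arc violates the property.

Vertices of $R\subseteq T$ have at most $b^{12}$ neighbors in $U$, so a link invalidates $O(b^{12})$ stored edges. The binary searches therefore cost $O((\delta N/L)\,b^{12}\log n)=O(N)$. All other queries cost $O(N+n^{0.9})$.
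\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
Apply Lemmas~\ref{lem:label} and~\ref{lem:close}, and let $X_1,\dots,X_q$ be the resulting classes. Put
\[
Y_i=\{w\in U: p(w)\text{ is a label of }X_i\text{ and }e(\{w\},X_i)\ge\eps\delta\}.
\]
For $u\in R^*$, let $i(u)$ be the index of its class. Let $Z$ consist of the vertices $u\in R^*$ with at most $\delta/100$ neighbors in $U\setminus Y_{i(u)}$. These sets take $O(N)$ counts to compute, and item~2 holds by definition.

Fix a stable cut. By Lemma~\ref{lem:links}, the labels of $X_i$ have a common side $\sigma(i)$. A vertex of $Y_i$ on the other side is incident to at least $\eps\delta-2\delta/\kappa\ge\eps\delta/2$ cut edges. So there are at most $4/\eps\le\delta/100$ such vertices, which proves item~1.

It remains to bound $|Z|$. Consider the arcs $(u,w)\in R^*\times U$ with $w\notin Y_{i(u)}$. For at most $\eps\delta N$ of them, $u$ is outside the class of $p(w)$. Each $w$ receives fewer than $\eps\delta$ of the others. So there are at most $2\eps\delta N$ such arcs, and $|Z|\ge N/100-200\eps N\ge N/200$.
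\end{proof}

\subsection{Putting Everything Together}\label{sec:together}

\begin{lemma}\label{lem:epochs}
With $O(n)$ queries we can partition $V$ into $O(n/\delta)$ cores.
\end{lemma}
\begin{proof}
Start with the cores of Section~\ref{sec:cores}, and run epochs while $N\ge10^{12}n/\delta$. Afterwards, make each free vertex a core of its own.

\paragraph{Algorithm.}
An epoch first applies Lemma~\ref{lem:consolidate}. For a free vertex $u$, let $P(u)$ be the class of $p(u)$ in the core system. Call $u$ \emph{clean} if at most $\delta/100$ of its edges are spent in that system. A clean vertex has at most $\delta/50$ neighbors outside $U\cup P(u)$. Count the neighbors of each free vertex in $U$ and in $P(u)$. There are two cases.
\begin{enumerate}
\item If more than $N/2$ free vertices have fewer than $\delta/5$ neighbors in $U$, add each clean such vertex $u$ to the core $p(u)$.
\item Otherwise \eqref{eq:assume} holds, and we apply Lemma~\ref{lem:cluster}. Form a multigraph whose nodes are the indices $1,\dots,q$ and the classes of the core system. It has an edge $\{i(u),P(u)\}$ for each clean $u\in Z$ with more than $\delta/5$ neighbors in $P(u)$. Remove $13$ maximal spanning forests from it, one after another, and \emph{reject} the vertices $u$ whose edges were removed. For each $i$, the clean unrejected vertices $u\in Z$ with $i(u)=i$, if there are any, form a new core.
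\end{enumerate}

\paragraph{Correctness.}
Fix a stable cut $\chi$. A vertex with fewer than $\delta/2$ neighbors off a given side must lie on that side. In case~1, the vertex $u$ has fewer than $\delta/5+\delta/50$ neighbors outside the solid set $P(u)$. So the cores stay solid.

In case~2, we show that $\chi(u)=\sigma(i(u))$ for every clean unrejected $u\in Z$. This implies that the new cores are solid. By Lemma~\ref{lem:cluster}, all but at most $\delta/50$ neighbors of $u$ in $U$ lie on side $\sigma(i(u))$. If $u$ has at most $\delta/5$ neighbors in $P(u)$, then at most $\delta/5+\delta/25$ of its neighbors are off that side, and the claim follows. It also follows if $P(u)$ lies on side $\sigma(i(u))$.

Call an edge $\{i(v),P(v)\}$ of the multigraph \emph{crossing} if $P(v)$ is not on side $\sigma(i(v))$. It remains to show that all crossing edges are removed. For such an edge, $v$ has more than $\delta/5$ neighbors on the side of $P(v)$. Since $v\in T$, it has at least $\delta/5-\delta/50$ neighbors on the other side. So $v$ is incident to at least $\delta/6$ cut edges, and there are at most $12$ crossing edges. One of the $13$ forests therefore has none. By maximality, this forest connects the ends of every edge that was not removed. Hence no such edge is crossing.

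\paragraph{Progress.}
We show by induction that every epoch removes at least $N/400$ free vertices. Let $Q$ be the number of cores at the start of an epoch, and put $q=0$ in case~1. By the induction hypothesis, the values of $N$ in the epochs so far sum to at most $400n$. Hence
\[
Q+q\le 2n/\delta+100\cdot400\,n/\delta\le10^5n/\delta.
\]
The core system has at most $8\delta Q$ spent edges, so at most $1600Q$ vertices are not clean. At most $13(Q+q)$ vertices are rejected. Together these number at most $2\cdot10^8n/\delta\le N/400$. Both cases start with at least $N/200$ candidates, which proves the claim. It follows that there are $O(\log n)$ epochs and $O(n/\delta)$ cores.

\paragraph{Query complexity.}
Over the whole run, the core system receives $O(n)$ links, and its classes merge $O(n/\delta)$ times. So the terms $t+\delta j$ in Lemma~\ref{lem:consolidate} sum to $O(n)$. The remaining cost is $O(N+n^{0.95})$ per epoch, which also sums to $O(n)$.
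\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solid}]
By Lemma~\ref{lem:epochs}, $V$ is partitioned into $Q=O(n/\delta)$ cores.

In the low-degree case, apply Lemma~\ref{lem:consolidate} once more, at cost $O(n)$. Every edge between different classes is now spent, and hence known. We output the classes.

In the high-degree case, we start $\delta+1$ empty forests on the set of cores. Their edges will stand for distinct edges of $G$. Call two cores \emph{equivalent} if they are connected in all these forests. No stable cut separates equivalent cores. For each core $X$ in turn, repeat the following until $X$ is finished.

List the cores that are not equivalent to $X$ and whose number of edges to $X$ is still unknown. Find the shortest prefix of the list that receives at least $\delta$ edges from $X$. If there is none, take the whole list, and let this be the last iteration for $X$. At most $\delta$ cores in the prefix are adjacent to $X$. So Corollary~\ref{cor:sparse} gives all their edge counts with $O(\delta+b)=O(\delta)$ queries. Insert each of these edges into a forest in which its ends are disconnected, skipping it if there is no such forest.

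Each iteration finishes a core, inserts at least $\delta$ edges, or makes two inequivalent cores equivalent. The forests hold at most $(\delta+1)Q$ edges, so there are $O(Q)$ iterations, of total cost $O(Q\delta)=O(n)$. In the end we know the number of edges between any two inequivalent cores. We output the unions of the equivalence classes.
\end{proof}

\section{Conclusion}

The deterministic cut-query complexity of edge connectivity in simple graphs is $\Theta(n)$. Two questions remain. The first is whether $O(n)$ queries suffice for weighted graphs. Our argument needs every vertex to have $\delta$ distinct neighbors, and we do not know a linear bound for weighted graphs even with randomization. The second is whether randomization helps at all for simple graphs, that is, whether a bounded-error algorithm can use $o(n)$ queries.

\appendix

\section{Computing the Labeling: Proof of Lemma~\ref{lem:label}}\label{app:label}

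\paragraph{Definitions.}
We keep the setting of Section~\ref{sec:cluster}. Thus $\delta\ge10^{12}$, $\kappa=10^6$, $|T|\ge N/3$, and each vertex of $T$ has at least $\delta/5$ neighbors in $U$. Put $s=\delta/100$ and $K=10^8$, and note that $K\le\delta/20$. A partition of $U$ is \emph{fine} if all its parts have size at most $s$.

The following lemma is our deterministic substitute for sampling $K$ edges at every vertex.

\begin{lemma}\label{lem:spread}
With $O(N+n^{0.95})$ queries we can find a set $H$ of $m\ge KN/6$ arcs from $T$ to $U$, with all out-degrees at most $K$, such that every fine partition has at most $m/2$ arcs of $H$ inside its parts.
\end{lemma}

We first derive the labeling from it.

\begin{proof}[Proof of Lemma~\ref{lem:label}]
View $H$ as an undirected multigraph on $U$. We decompose it without further queries, starting from the single \emph{active} part $U$. Suppose that an active part $X$ has a nonempty subset $A$ with $|A|\le|X|/2$ that is joined to $X\setminus A$ by at most $\min\{2\delta,\kappa|A|\}$ arcs of $H$. Then we split $X$ into $A$ and $X\setminus A$. Both are active, except that $A$ becomes inactive if $|A|\le2\delta/\kappa$. We repeat this until no split applies.

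The inactive sets are disjoint, so the splits that create them cut at most $\kappa N$ arcs. In every other split, both sides have more than $2\delta/\kappa$ vertices. The minimal such sides are disjoint and outnumber these splits. So there are at most $\kappa N/(2\delta)$ of these splits, and they also cut at most $\kappa N$ arcs.

The labels are the final parts of size more than $s$. There are at most $100N/\delta$ of them, and all are active. Let $R$ be the set of vertices of $T$ in these parts, each labeled by its part. The other parts extend by singletons to a fine partition, so they contain at most $m/2$ arcs. Hence the parts that are labels contain at least
\[
m/2-2\kappa N\ge KN/12-2\kappa N\ge KN/20
\]
arcs. Out-degrees are at most $K$, so $|R|\ge N/20$.

Fix a stable cut. It cuts at most $2\delta$ arcs of $H$. For a label $X$, let $\sigma(X)$ be a side containing at least half of $X$, and let $A_X$ be the set of vertices of $X$ on the other side. Since no split applies to $X$, at least $\kappa|A_X|$ arcs inside $X$ are cut. Summing over the labels gives $\sum_X|A_X|\le2\delta/\kappa$.
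\end{proof}

To prove Lemma~\ref{lem:spread}, we grow $H$ from the empty set. A vertex of $T$ is \emph{available} while its out-degree is less than $K$.

\begin{proof}[Proof of Lemma~\ref{lem:spread} in the high-degree case]
Go through the vertices $w\in U$. If $w$ has at least $2s$ available neighbors, call it a \emph{center}, learn all these neighbors $v$, and add the arcs $(v,w)$ to $H$. Since $2s\ge b$, the cost is $O(N+m)=O(N)$. In a fine partition, at most half of the arcs into a center come from its own part.

Let $T'$ be the set of vertices still available at the end. Each of them is adjacent to fewer than $K$ centers, and hence to at least $\delta/5-K\ge0.15\delta$ non-centers in $U$. A non-center has fewer than $2s=0.02\delta$ neighbors in $T'$. So $|T'|<N/6$, and $m\ge K|T\setminus T'|\ge KN/6$.
\end{proof}

For the low-degree case we need the potential. The \emph{matrix of a partition} of $U$ has entry $1$ at $(v,u)$ if $v$ and $u$ are in the same part, and $0$ otherwise. Let $\mathcal M$ be the convex hull of the matrices of the fine partitions. Every $M\in\mathcal M$ is positive semidefinite, with nonnegative entries, unit diagonal and row sums at most $s$. With $\eta=1/48$, define
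\[
f_H(M)=\eta\sum_{(v,u)\in H}M_{vu}+\ln\det(I+M),\qquad \Phi(H)=\max_{M\in\mathcal M}f_H(M).
\]
This is the objective of follow-the-regularized-leader with the regularizer of~\cite{Chr14}. We must control it when a whole batch of arcs is added at once, even if many of them have the same head.

\begin{claim}\label{claim:potential}
Let $M$ maximize $f_H$, and let $J\subseteq U$ satisfy $\sum_{v'\in J\setminus\{v\}}M_{vv'}\le1$ for all $v\in J$. Let $H'$ be obtained from $H$ by adding, for each $v\in J$, a new arc $(v,u_v)$ with $M_{vu_v}\le1/8$. Then $\Phi(H')\le\Phi(H)+\eta|J|/4$.
\end{claim}
\begin{proof}
Fix $M'\in\mathcal M$. Put $P=I+M$, $P'=I+M'$ and
\[
\Delta=(P^{-1/2}P'P^{-1/2})^{1/2}-I.
\]
This matrix is symmetric, with eigenvalues $z_i>-1$. Since $M$ is a maximizer over a convex set, $\langle\nabla f_H(M),M'-M\rangle\le0$. Subtracting this linear term gives
\begin{align}
f_H(M')-f_H(M)&\le\ln\det P'-\ln\det P-\operatorname{tr}\big(P^{-1}(P'-P)\big)\notag\\
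&=\sum_i\big(2\ln(1+z_i)-2z_i-z_i^2\big)\le-\|\Delta\|_F^2.\label{eq:bregman}
\end{align}
The last step uses $\ln(1+z)\le z$. It is a special case of Talagrand's Gaussian transport inequality~\cite{Tal96}.

Let $a_v$ be the $v$-th column of $P^{1/2}$. Then $P_{vu}=a_v^{\top}a_u$ and $P'_{vu}=a_v^{\top}(I+\Delta)^2a_u$. Both matrices have all diagonal entries equal to $2$, so $\|a_u\|=\|(I+\Delta)a_u\|=\sqrt2$. Therefore, for all $v$ and $u$,
\[
M'_{vu}-M_{vu}=(\Delta a_v)^{\top}\big(a_u+(I+\Delta)a_u\big)\le2\sqrt2\,\|\Delta a_v\|.
\]
The Gram matrix of $(a_v)_{v\in J}$ is the restriction of $P$ to $J$. It is nonnegative with row sums at most $3$, so its spectral norm is at most $3$. Hence $\sum_{v\in J}a_va_v^{\top}\preceq3I$ and $\sum_{v\in J}\|\Delta a_v\|^2\le3\|\Delta\|_F^2$. By Cauchy--Schwarz,
\[
\sum_{v\in J}M'_{vu_v}\le|J|/8+\sqrt{24|J|}\,\|\Delta\|_F.
\]
Together with \eqref{eq:bregman}, this gives
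\[
f_{H'}(M')-\Phi(H)\le\frac{\eta|J|}8+\eta\sqrt{24|J|}\,\|\Delta\|_F-\|\Delta\|_F^2\le\frac{\eta|J|}8+6\eta^2|J|=\frac{\eta|J|}4.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:spread} in the low-degree case]
We add batches of arcs while $|H|<KN/6$. During this time at least $N/6$ vertices are available.

Let $M$ maximize $f_H$. There is a set $J$ of at least $N/(24s)$ available vertices that satisfies the hypothesis of Claim~\ref{claim:potential}. To see this, sample each available vertex independently with probability $1/(2s)$. Keep a sampled vertex $v$ if the sum of $M_{vv'}$ over the other sampled vertices $v'$ is at most $1$. By Markov's inequality, a sampled vertex is kept with probability at least $1/2$. So some outcome keeps at least $N/(24s)$ vertices. The matrix $M$ is known, so we can choose such a set $J$ deterministically and without queries.

For $v\in J$, let $B_v$ consist of the out-neighbors of $v$ in $H$ and the vertices $u$ with $M_{vu}>1/8$. Then $|B_v|\le K+8s<\delta/5$, so $v$ has a neighbor $u_v\in U\setminus B_v$. Corollary~\ref{cor:blocked}, applied in $G[U]$, finds one for every $v\in J$ with $O(|J|+\delta n^{0.9}\log n)$ queries. Add the arcs $(v,u_v)$ to $H$.

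There are $O(\delta)$ batches, so the total cost is $O(N+\delta^2n^{0.9}\log n)=O(N+n^{0.95})$.

By Hadamard's inequality, $\Phi(\emptyset)\le N\ln2\le N$. So Claim~\ref{claim:potential} gives $\Phi(H)\le N+\eta m/4$ at the end. Let $M$ be the matrix of any fine partition. Since $\ln\det(I+M)\ge0$, the number of arcs of $H$ inside its parts is at most
\[
\Phi(H)/\eta\le48N+m/4\le m/2.\qedhere
\]
\end{proof}

\end{document}
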